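\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sfk}{\mathsf{k}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfS}{\mathsf{S}}
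\newcommand{\tX}{\widetilde{X}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\qvol}{qvol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\td}{td}

\begin{document}

\title{The Quantum Volume of an Adjoint Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14N35 (Primary); 14E05, 14E30, 53D45 (Secondary)}
\keywords{Gromov--Witten theory, minimal model program, volume, wall-crossing, quantum $K$-theory, $p$-curvature}

\begin{abstract}
Let $X$ be a smooth complex projective variety. From the small quantum cohomology of $X$ we construct a function on the cone of adjoint classes $\omega+tK_X$, the quantum volume. We prove that it is continuous and piecewise polynomial, that along any ray in the canonical direction its number of pieces is bounded by the Betti numbers, and that it is invariant under blow-ups. Its leading term is both a birational and a symplectic invariant of $X$. No positivity, semisimplicity or convergence is assumed. The quantum volume should equal the classical volume. We do not prove this in general, but for non-uniruled varieties we reduce it to the non-vanishing of certain one-point descendant invariants. The proofs rest on an estimate for nilpotent elements of quantum cohomology, which we obtain from quantum $K$-theory at roots of unity.
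\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, and let $\omega$ be an ample class. The minimal model program with scaling moves $\omega$ along the ray $\omega+tK_X$, $t\ge 0$, and modifies the variety whenever this class ceases to be nef. The intersection numbers of the successive models are recorded by the \emph{volume}
\[
\vol(\alpha)=\limsup_{m\to\infty}\frac{n!}{m^n}\,h^0(X,m\alpha).
\]
Ruan proposed that there should be a quantum minimal model program, in which birational modifications are reflected in quantum cohomology~\cite{Ruan}. For crepant modifications this is the Crepant Transformation Conjecture, which Coates--Iritani--Jiang proved in genus zero for toric complete intersections~\cite{CIJ}. For discrepant modifications one expects quantum cohomology to decompose. Gonz\'alez--Woodward showed that the transition times of the toric minimal model program are valuations of eigenvalues of quantum multiplication by $c_1$~\cite{GW}, and Iritani proved a decomposition theorem for blow-ups along smooth centres~\cite{Iritani}. The latter is the basis of the theory of atoms~\cite{KKPY}.

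These results start from an explicit birational map between smooth varieties or orbifolds. The models that occur in a general minimal model program are singular, and have no such description. In this paper we go in the opposite direction. We start from the quantum cohomology of an arbitrary $X$, discard the splittings that have occurred by time $t$, and extract a volume function from what remains.

\subsection{The Main Result}
\label{sec:intro_main}

Let $\cK_X\subset H^2(X;\RR)$ be the open cone of classes that are positive on the closed cone of curves minus the origin, and set
\[
\Adj_X=\cK_X+\RR_{\ge0}K_X .
\]
Take a generic $\omega\in\cK_X$ and give the Novikov monomial $Q^\beta$ the valuation $\omega\cdot\beta$. For $t>0$, divide the eigenvalues of $c_1(X)\star$ on even cohomology into \emph{clusters}: two eigenvalues are in the same cluster if their difference has valuation greater than $t$. Let $e_c$ be the idempotent of a cluster $c$, and let $\bar\alpha_c$ be the mean eigenvalue of $\alpha\star$ on the image of $e_c\star$. The \emph{quantum volume} of $\alpha=\omega+tK_X$ is
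\begin{equation}
\label{eq:qvol}
\qvol_X(\alpha)=\text{the coefficient of $Q^0$ in }\ \sum_c\int_X e_c\star(\alpha-\bar\alpha_c)^{\star n}.
\end{equation}
The idempotents have poles in $Q$, and both they and their expansions jump as $(\omega,t)$ varies. So it is not obvious that \eqref{eq:qvol} has any regularity at all.

\begin{theorem}
\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n\ge1$.
\begin{enumerate}
\item Formula \eqref{eq:qvol} extends to a continuous function $\qvol_X\colon\Adj_X\to\RR$. On each chamber of a locally finite rational polyhedral decomposition it is a homogeneous polynomial of degree $n$ with rational coefficients. It equals $\alpha^n$ on $\cK_X$.
\item For every $\omega\in\cK_X$, the function $t\mapsto\qvol_X(\omega+tK_X)$ on $[0,\infty)$ has at most $\dim H^{\rm even}(X)$ polynomial pieces.
\item Let $\varphi\colon\tX\to X$ be the blow-up along a smooth subvariety of codimension $r\ge2$, with exceptional divisor $E$. Suppose that $\tilde\omega=\varphi^*\omega-(r-1)t_0E$ lies in $\cK_{\tX}$ and that $\omega+t_0K_X\in\cK_X$. Then for all $t\ge t_0$:
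\[
\qvol_{\tX}(\tilde\omega+tK_{\tX})=\qvol_X(\omega+tK_X).
\]
\end{enumerate}
\end{theorem}

\noindent Here:
\begin{itemize}
\item There are two kinds of wall. Across a \emph{discrepant} wall a cluster splits. A \emph{crepant} wall is parallel to $K_X$, and across it the expansion in $Q$ changes, as it does in the Crepant Transformation Conjecture. Part (1) gives continuity across both.
\item In part (3), $t_0$ is the time at which the minimal model program contracts $E$. The classical volume satisfies the same identity.
\item The quantum volume does not change if we turn on a homogeneous parameter of big quantum cohomology (Theorem~\ref{thm:bulk}). This is needed for part (3).
\end{itemize}

\begin{corollary}
\label{cor:main}
The limit
\[
\qvol(X)=\lim_{t\to\infty}t^{-n}\qvol_X(\omega+tK_X)
\]
is a rational number which does not depend on $\omega$. It is a birational invariant of $X$, and it takes the same value on two smooth projective varieties that carry symplectomorphic K\"ahler forms. If $X$ has a smooth minimal model then $\qvol(X)=\vol(K_X)$.
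\end{corollary}

\subsection{Comparison with the Classical Volume}

The classical volume does not change when we add a divisor that has already been contracted. The quantum volume has a similar property, in which the divisors are specified by Gromov--Witten invariants. For a curve class $\beta$ with $K_X\cdot\beta<0$, set
\[
j_\beta=\ev_*\big(\psi^{-K_X\cdot\beta-1}\cap[X_{0,1,\beta}]^{\rm vir}\big)\in H^2(X;\QQ),
\]
and for $\alpha\in\Adj_X$ set
\[
\cE_X(\alpha)=\bigcap_{a>0}\operatorname{span}_\RR\{j_\beta:\alpha\cdot\beta<-a\}.
\]

\begin{theorem}
\label{thm:gradient}
Suppose that $X$ is not uniruled. Let $U\subset\Adj_X$ be open and convex, and suppose that $D\in\cE_X(\alpha)$ for all $\alpha\in U$. Then $\qvol_X$ is constant along the lines in $U$ parallel to $D$.
\end{theorem}

Write $N_\sigma(\alpha)$ for the negative part of the divisorial Zariski decomposition~\cite{Nakayama} of the divisor class that has the same degrees as $\alpha$ on curves.

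\begin{conjecture}
\label{conj}
If $X$ is not uniruled and $\alpha\in\Adj_X$, then every component of $N_\sigma(\alpha)$ lies in $\cE_X(\alpha)$.
\end{conjecture}

\begin{theorem}
\label{thm:comparison}
Assume Conjecture~\ref{conj} in dimension $n$. Then
\[
\qvol_X(\omega+tK_X)=\vol(\omega+tK_X)
\]
for every non-uniruled $X$ of dimension $n$, every ample $\omega$ and every $t\ge0$.
\end{theorem}

In that case the volume function of the minimal model program with scaling, through all of its flips, would be a symplectic invariant of $(X,\omega)$, with a number of pieces bounded by the Betti numbers. For the related question of symplectic invariance of Kodaira dimension for threefolds, see Wu~\cite{Wu}.

\subsection{Roots of Unity and Earlier Work}

The main ingredient is Theorem~\ref{thm:estimate}. It says that $e_c\star(\alpha-\bar\alpha_c)^{\star n}$ has no poles in $Q$, although $e_c$ does, and that its constant term is a multiple of the point class. The proof is arithmetic.

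The use of $p$-curvature to control a connection in characteristic zero goes back to Katz~\cite{Katz}. Chen~\cite{Chen} and Pomerleano--Seidel~\cite{PS} studied the quantum connection of a monotone symplectic manifold in this way. The idea of comparing the splitting of the connection with a Frobenius twist of the quantum idempotents is taken from their work. In our generality Gromov--Witten invariants need not be integral, so we use quantum $K$-theory. Its difference equations are due to Givental--Tonita~\cite{GT} and Iritani--Milanov--Tonita~\cite{IMT}. Their $p$-curvature at roots of unity was studied, in quasimap theory, by Koroteev--Smirnov~\cite{KS} and Bai--Lee~\cite{BL}.

What we add is to regard the $p$-adic valuation of $\zeta_p-1$ as the time $t$ of the minimal model program. We then compute the valuation of a single operator in two ways: from the differential equation at time $t$, and from the Adams operation at the large radius limit.

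\subsection{A Note on Hypotheses}

Theorem~\ref{thm:main}, Corollary~\ref{cor:main} and Theorem~\ref{thm:gradient} are unconditional. Only Theorem~\ref{thm:comparison} depends on Conjecture~\ref{conj}. We have not been able to prove that conjecture, and so the identification of the two volumes is not established in general. The difficulty is caused by divisors whose covering curves all pass through the singular locus of the model on which they are contracted.

\subsection{Plan of the Paper}

We define the quantum volume and state the main estimate in \S\ref{sec:families}. We set up a $p$-local version of quantum $K$-theory in \S\ref{sec:K}, and use it to prove the estimate in \S\ref{sec:proof}. Wall-crossing is treated in \S\ref{sec:walls}, blow-ups in \S\ref{sec:blowup}, and the classical volume in \S\ref{sec:classical}.

\subsection{Notation}
\begin{itemize}
\item $H=H^{\rm even}(X;\CC)$, with Poincar\'e pairing $(\cdot,\cdot)$. Degrees are complex degrees, $H^{(k)}=H^{2k}(X;\CC)$, and $\pt\in H^{(n)}$ is the class of a point.
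\item $X_{0,k,\beta}$ is the moduli stack of genus-zero $k$-pointed stable maps of class $\beta$.
\item $\psi^m$, as an operator on $H$, is the Adams operation. It acts on $H^{(k)}$ by $m^k$.
\end{itemize}

\section{Quantum Cohomology in Families}
\label{sec:families}

In this section we fix a class of parameters for big quantum cohomology, construct the chambers, and state the main estimate.

\subsection{Families}

\begin{definition}
A \emph{family} for $X$ consists of:
\begin{itemize}
\item a lattice $M$ and a full-dimensional, strictly convex, rational polyhedral cone $\sigma\subset M^\vee_\RR$, with interior $\sigma^\circ$;
\item a homomorphism $\iota\colon H_2(X;\ZZ)\to M$ such that $\iota^*\sigma^\circ\subset\cK_X$;
\item an element $\sfk\in M^\vee_\QQ$ such that $\iota^*\sfk=K_X$;
\item an element $\tau\in H\otimes R$ without constant term and homogeneous of degree one. Here $R=\CC[\![\sigma^\vee\cap M]\!]$, and the monomial $x^m\in R$ has degree $-\sfk(m)$.
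\end{itemize}
The family is \emph{standard} if $M=H_2(X;\ZZ)/\text{torsion}$, $\iota$ is the projection and $\tau=0$.
\end{definition}

Let $\star$ be the big quantum product on $H\otimes R$ at the parameter $\tau$, with $Q^\beta=x^{\iota(\beta)}$. For $\xi\in M^\vee_\CC$ let $\partial_\xi$ be the derivation $x^m\mapsto\xi(m)x^m$, and set
\[
\kappa(\xi)=\iota^*\xi+\partial_\xi\tau .
\]
The two-point descendant invariants define a series $\sfM\in\End(H)[z^{-1}][\![\sigma^\vee\cap M]\!]$ with constant term $1$, such that
\begin{equation}
\label{eq:M}
(z\partial_\xi+\iota^*\xi)\circ\sfM=\sfM\circ(z\partial_\xi+\kappa(\xi)\star)
\end{equation}
and $(\sfM(-z)a,\sfM(z)b)=(a,b)$. The series $\sfM1$ is the $J$-function; see for example~\cite[\S2]{Iritani}. The \emph{Euler element} is $-\kappa(\sfk)$. In a standard family it equals $c_1(X)$.

\begin{lemma}
\label{lem:potential}
On a local factor of $H\otimes\overline{\Frac R}$ where the Euler element has eigenvalue $u$, the element $\kappa(\xi)$ has eigenvalue $\partial_\xi u$.
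\end{lemma}

\begin{proof}
Let $e$ be the projection to the factor, and let $\lambda(\xi)$ be the eigenvalue of $\kappa(\xi)$. Equation \eqref{eq:M} gives $\partial_\eta(\kappa(\xi)\star)=\partial_\xi(\kappa(\eta)\star)$. Multiply by $e$ and take traces. Since $\partial_\eta e$ is block off-diagonal, we obtain $\partial_\eta\lambda(\xi)=\partial_\xi\lambda(\eta)$. Homogeneity gives $\partial_\sfk\lambda(\xi)=-\lambda(\xi)$, and so $\lambda(\xi)=-\partial_\xi\lambda(\sfk)=\partial_\xi u$.
\end{proof}

\subsection{Chambers and Clusters}
\label{sec:chambers}

Consider the square-free part of the characteristic polynomial of the Euler element. Its discriminant is a non-zero homogeneous element of $R$, whose Newton polyhedron has finitely many vertices $v$. Let $\sigma_v\subset\sigma$ be the normal cone at $v$. In $\CC[\![\sigma_v^\vee\cap M]\!]$ the discriminant is a monomial times a unit. By the toric Abhyankar--Jung theorem~\cite[\S6]{PR}, the distinct eigenvalues $u_i$ therefore lie in $\CC[\![\sigma_v^\vee\cap\frac1dM]\!]$ for some $d$. They have no constant term. Their differences divide the discriminant, so
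\[
u_i-u_j=x^{m_{ij}}\cdot\text{unit},\qquad \sfk(m_{ij})=-1 .
\]
It follows that the corresponding idempotents are Laurent series: they become power series after multiplication by a monomial.

Remove from $\sigma^\circ+\RR_{\ge0}\sfk$ the following finitely many hyperplanes:
\begin{itemize}
\item the \emph{crepant walls} $(v-v')^\perp$, where $v\ne v'$ are vertices. These contain $\sfk$.
\item the \emph{discrepant walls} $m_{ij}^\perp$, for all $v$ and all $i\neq j$. These do not contain $\sfk$.
\end{itemize}
The connected components of the complement are the \emph{chambers}. We say that $(w,t)\in\sigma^\circ\times\RR_{>0}$ lies in a chamber if $\alpha=w+t\sfk$ does.

A chamber determines a vertex $v$, by the condition $w\in\sigma_v$. It also determines a partition of the $u_i$ into \emph{clusters}: $u_i$ and $u_j$ are in the same cluster if $\alpha(m_{ij})>0$, that is, if $w(m_{ij})>t$. For a cluster $c$, let $e_c$ be its idempotent and let $\bar u_c$ be the mean of its eigenvalues, counted with multiplicity. Set
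\[
\nu_c(\xi)=e_c\star\big(\kappa(\xi)-\partial_\xi\bar u_c\big).
\]
Powers of $\nu_c(\xi)$ are quantum powers, and $\nu_c(\xi)^0=e_c$.

\begin{definition}
On a given chamber, let $F_c(\xi)$ be the coefficient of $x^0$ in $\int_X\nu_c(\xi)^n$, and let $F=\sum_cF_c$. These are homogeneous polynomials of degree $n$ in $\xi$. The \emph{quantum volume} of the family is the function $V$ which on this chamber is given by $V(\alpha)=F(\alpha)$.
\end{definition}

For a standard family this is \eqref{eq:qvol}.

\subsection{The Main Estimate}

Let $w\in\sigma^\circ$ be integral, possibly on a crepant wall. Substitute $x^m=y^mT^{w(m)}$, where the $y^m$ are the monomials of a second copy of $\CC[M]$, and let $k$ be an algebraic closure of $\CC(y)$. Replacing $w$ by a multiple, we assume that all $u_i$ lie in $k[\![T]\!]$. Write $\ord$ for the order in $T$.

Let $t>0$ be irrational, and define clusters by the condition $\ord(u_i-u_j)>t$. Since $\partial_w=T\partial_T$, Lemma~\ref{lem:potential} shows that the eigenvalues of $\kappa(w)$ define the same clusters. Fix a cluster $c$ and write $\nu=\nu_c(w)\in H\otimes k(\!(T)\!)$.

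\begin{theorem}
\label{thm:estimate}
\
\begin{enumerate}
\item For all $l\ge0$ we have $\ord\nu^l\ge(l-n)t$.
\item We have $\nu^n\equiv f\cdot\pt \pmod T$, where $f\in k$ is a constant: $f\in\CC$.
\item Suppose that $f\ne0$, and set $\gamma=\int_X\nu^{n-1}\big/\int_X\nu^n$. Then $\nu^{n-1}-\gamma\nu^n\equiv C\pmod T$ for some $C\in H^{(n-1)}\otimes k$.
\item Suppose in addition that $C\in H^{(n-1)}$. Then $i+jt$ is bounded below as $T^iz^j$ ranges over the monomials that occur in $\sfM^{-1}\circ(C\cup)\circ\sfM$.
\end{enumerate}
\end{theorem}

We prove this in \S\ref{sec:proof}. Let us first record what it says on a chamber.

\begin{corollary}
\label{cor:estimate}
Fix a chamber and a cluster $c$.
\begin{enumerate}
\item If $x^m$ occurs in $\nu_c(\xi_1)\star\cdots\star\nu_c(\xi_l)$, then $w(m)\ge(l-n)t$ for all $(w,t)$ in the chamber. The inequality is strict unless $m=0$ and $l=n$.
\item Let $(w,t)$ lie in the chamber and be as in Theorem~\ref{thm:estimate}, with $F_c(w)\ne0$. Then the derivative of $F_c$ at $w$ in the direction $\xi$ is $n\,(C,\iota^*\xi)$.
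\item $F_c(\xi)$ depends only on $\iota^*\xi$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By polarization, the coefficient of $x^m$ in $\nu_c(\xi)^l$ is a non-zero polynomial in $\xi$. It is therefore non-zero at $\xi=w$ for a dense set of rational $w$. Theorem~\ref{thm:estimate}(1), applied to multiples of $(w,t)$, gives the inequality on a dense subset of the chamber, and hence on all of it. Strictness follows because the chamber is open.

(2) The derivative is $n$ times the constant term of
\[
\int_X\nu^{n-1}\star\nu_c(\xi)=\big(\nu^{n-1}-\gamma\nu^n,\ \kappa(\xi)-\partial_\xi\bar u_c\big)+\gamma\int_X\nu^n\star\nu_c(\xi).
\]
By (1), this constant term is the reduction modulo $T$. Also by (1), $\ord\gamma\ge-t$ and the last integral has order greater than $t$. Finally $\kappa(\xi)-\partial_\xi\bar u_c\equiv\iota^*\xi$ modulo $T$.

(3) If $F_c\neq0$ then (2) applies at a Zariski-dense set of points $w$.
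\end{proof}

\section{$p$-Local Quantum $K$-Theory}
\label{sec:K}

In this section we approximate the quantum connection of a family by difference equations with $p$-integral coefficients, and compute their $p$-curvature. Ordinary quantum $K$-theory does not quite serve, because the Todd class shifts $\tau$ by a non-zero constant. We cancel this shift by a twist, which makes sense after localizing at $p$.

Throughout we fix a family and an integral $w\in\sigma^\circ$. We identify $K^0_{\rm top}(X)\otimes\CC$ with $H$ by the Chern character, and set $q=e^{-z}$. Let $P$ be the class of a topological line bundle with $c_1(P)=\iota^*w$, and let $\sfs$ be the substitution $T\mapsto qT$. Let $\phi$ be the substitution $y^m\mapsto y^{pm}$, $T\mapsto T^p$.

\begin{proposition}
\label{prop:K}
After rescaling the monomials $x^m$ by a character of $M$, there is a series $\sfS\in\End(H)[(q-1)^{-1}][y^{\pm}][\![T]\!]$ such that
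\begin{equation}
\label{eq:S}
\sfS=\Delta\circ\sfM\circ G .
\end{equation}
Here $\Delta$ is the cup product with a unit of $H[\![z]\!]$, and $G$ is a unit of $\End(H)[y^\pm][\![z,T]\!]$ which reduces to $\Delta^{-1}$ modulo $T$. Define $A$ by
\[
A\,\sfs=\sfS^{-1}\circ P^{-1}\sfs\circ\sfS .
\]
For each $N$ there is a finitely generated subring $\mathfrak o\subset\CC$ such that, for every embedding $\mathfrak o\hookrightarrow\ZZ_p$, there is a matrix $A_p$ with entries in $\ZZ_p[q^\pm,y^\pm][\![T]\!]$ with the following properties.
\begin{enumerate}
\item $A_p\equiv A\pmod{T^N}$.
\item Let $\zeta$ be a primitive $p$th root of unity, $a=A_p|_{q=1}$ and $\Pi=(A_p\,\sfs)^p|_{q=\zeta}$. Then
\[
\Pi=\Phi\circ\phi(a)\circ\Phi^{-1},\qquad \Phi\equiv\sfS(\zeta)^{-1}\circ\theta\circ\psi^p\pmod{T^N},
\]
where $\Phi$ has entries in $\QQ_p(\zeta)[y^\pm][\![T]\!]$ and $\theta$ is the cup product with an invertible class.
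\end{enumerate}
\end{proposition}

The rest of this section contains the proof.

\subsection{The Twist}

For $1\le j\le n+1$ set $c_j=(-1)^{j-1}\binom{n+1}{j}$. Then $\sum c_j=1$, and $\sum c_jj^k=0$ for $1\le k\le n$. Set
\[
g(u)=\prod_{j=1}^{n+1}(1-u^j)^{c_j},\qquad
\vartheta(u)=\frac{1-u}{g(u)}=\prod_{j=1}^{n+1}(1+u+\cdots+u^{j-1})^{-c_j}.
\]
With $\rho=\prod j^{-c_j}$ we have
\begin{equation}
\label{eq:todd}
\td(s)\,\vartheta(e^{-s})=\rho\prod_j\td(js)^{c_j}=\rho\,\big(1+O(s^{n+1})\big).
\end{equation}
If $m$ is a power of a prime $p>n+1$, then $g$ has neither a zero nor a pole at a non-trivial $m$th root of unity, and
\begin{equation}
\label{eq:norm}
\prod_{\eta^m=1}g(\eta u)=g(u^m).
\end{equation}
Regard $\vartheta$ as a multiplicative characteristic class. On each moduli space of stable maps, with universal curve $\pi$ and universal map $f$, we twist the virtual structure sheaf by $\vartheta\big((R\pi_*f^*TX)^\vee\big)$.

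Consider first the \emph{fake} theory, in which the Euler characteristic is replaced by the right-hand side of the Hirzebruch--Riemann--Roch formula. For an input $\mathbf t\in H\otimes R$ without constant term, define
\begin{equation}
\label{eq:twopoint}
\sfS\,b=b+\sum_i\Phi^i\Big\langle\!\!\Big\langle b,\frac{\Phi_i}{1-qL}\Big\rangle\!\!\Big\rangle_{\mathbf t},
\end{equation}
where $\{\Phi_i\}$ and $\{\Phi^i\}$ are dual bases for the twisted pairing and $L$ is the cotangent line. The columns of $\sfS$ span a tangent space to the Lagrangian cone of this theory.

By the theorems of Coates--Givental (\cite{CG} and \cite[\S5]{GT}), that cone is obtained from the cohomological cone by two operations. The first multiplies $Q^\beta$ by $\rho^{-K_X\cdot\beta}$, which we absorb by rescaling $x^m$. The second is the cup product with a class $\Delta$. If $\sum_{i\geq 1} s_i s^i/i!$ is the logarithm of $\rho^{-1}$ times \eqref{eq:todd}, then the polar part of $\log\Delta$ is $\pm z^{-1}\sum_{2\le l\le n}s_{l-1}\mathrm{ch}_l(TX)$. This vanishes by \eqref{eq:todd}, and so $\Delta$ is a unit of $H[\![z]\!]$.

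Thus \eqref{eq:S} holds, with $\sfM$ evaluated at a parameter which is a formal function of $\mathbf t$. This function has invertible linear part and no constant term. We choose $\mathbf t$ so that its value is $\tau$.

\subsection{The $p$-Local Euler Characteristic}

The virtual Kawasaki formula~\cite[\S4]{GT} writes the Euler characteristic on a moduli space of stable maps, or on its quotient by permutations of the marked points, as a sum over the components of the inertia stack. Let $\chi_p$ be the sum over those components on which the automorphism has $p$-power order.

\begin{lemma}
\label{lem:integral}
Let $p>n+1$. Then $\chi_p$ takes values in $\ZZ_p$ on integral $K$-classes twisted by $\vartheta$.
\end{lemma}

\begin{proof}
The moduli space is a proper quotient stack, so its topological $K$-ring tensored with $\ZZ_p$ is a finite $\ZZ_p$-algebra. It is therefore a product of local rings. Each component of the inertia stack gives a character of this algebra, namely the trace of the automorphism. This character is congruent to the rank modulo the maximal ideal of $\overline\ZZ_p$ exactly when the automorphism has $p$-power order, as one sees from the exterior powers of a faithful vector bundle. Hence $\chi_p=\chi(\epsilon\otimes-)$ for an integral idempotent $\epsilon$. In the factor cut out by $\epsilon$, every class whose rank is prime to $p$ is invertible. The twisting class is a product of such classes and their inverses.
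\end{proof}

Truncate $\mathbf t$ modulo $T^N$. Let $\mathfrak o$ be generated by its coefficients in an integral basis and by the inverses of $N!$ and $(n+1)!$. Given $\mathfrak o\hookrightarrow\ZZ_p$, define $\sfS_p$ by \eqref{eq:twopoint}, using $\chi_p$ and treating the truncated input permutation-equivariantly~\cite{G7}. The Adams operations on the ground ring act trivially on $\QQ_p$ and raise monomials in $y$ and $T$ to powers.

An automorphism of order $p$ either permutes $p$ marked points or tails, or is a deck transformation of a $p$-fold cover. In each case the contribution is divisible by $T^p$. Hence $\sfS_p\equiv\sfS$ modulo $T^N$.

The Taylor coefficients of $\sfS_p$ at $q=0$ are polynomials in the coefficients of the input. By Lemma~\ref{lem:integral} they take values in $\ZZ_p$ at integer points, and hence at $\ZZ_p$-points. So $\sfS_p$ has a $p$-integral expansion at $q=0$.

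\subsection{The Adelic Description}

We use the adelic description of quantum $K$-theory due to Givental--Tonita~\cite[\S\S6--8]{GT}, in its permutation-equivariant form~\cite{G7,G10}. For the present theory it reads as follows.
\begin{itemize}
\item[(a)] The coefficients of $\sfS_p$ are rational functions of $q$, with poles only at roots of unity of $p$-power order.
\item[(b)] The expansions of the columns of $\sfS_p$ at $q=1$ span a tangent space to the cone of the fake theory.
\item[(c)] For a primitive $m$th root of unity $\zeta$, where $m$ is a power of $p$, we have
\begin{equation}
\label{eq:adelic}
\sfS_p(y,T,\zeta e^{-z})=\Delta_\zeta(z)\circ\psi^m\circ\sfS_p(y^m,T^m,e^{-m^2z})\circ B_\zeta(z),
\end{equation}
where $\Delta_\zeta$ is the cup product with a class independent of $y$ and $T$, and both $\Delta_\zeta$ and $B_\zeta$ are regular and invertible at $z=0$.
\end{itemize}

The references treat $\chi$ in place of $\chi_p$, with no twist. Neither change affects their argument, for the following reasons. That argument decomposes each inertia component into a head or a stem, with arms, legs and a tail attached. An automorphism has $p$-power order if and only if it has $p$-power order on the stem and induces automorphisms of $p$-power order on the attached pieces. So the decomposition restricts to $\chi_p$. The twist affects only the contribution of $R\pi_*f^*TX$ to the Kawasaki integrand, where it replaces each factor $1-u$ by $g(u)$. The function $1-u$ enters the computation of the stem contributions through its simple zero at $u=1$, its invertibility at the other $m$th roots of unity, and the identity $\prod_{\eta^m=1}(1-\eta u)=1-u^m$. The function $g$ has the same three properties, by \eqref{eq:todd} and \eqref{eq:norm}.

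\begin{proof}[Proof of Proposition~\ref{prop:K}]
Define $A_p$ by $A_p\,\sfs=\sfS_p^{-1}\circ P^{-1}\sfs\circ\sfS_p$. Then (1) holds.

By (b) and \eqref{eq:M}, the span of the columns of $\sfS_p$ at $q=1$ is preserved by $\iota^*w+zT\partial_T$. It is therefore preserved by $P^{-1}\sfs=\exp(-\iota^*w-zT\partial_T)$, and so $A_p$ is regular at $q=1$. Near $q=\zeta$, put $T'=T^m$ and $z'=m^2z$. On functions of $T'$ we have
\begin{equation}
\label{eq:commute}
P^{-1}\sfs\circ\psi^m=\psi^m\circ\exp\big(-\tfrac1m(\iota^*w+z'T'\partial_{T'})\big).
\end{equation}
So \eqref{eq:adelic} shows that $A_p$ is regular at $q=\zeta$ too. Its coefficients are thus Laurent polynomials in $q$. They are $p$-integral because their expansions at $q=0$ are.

Now take $m=p$ and raise \eqref{eq:commute} to the $p$th power. With \eqref{eq:adelic}, this gives at $z=0$
\[
\Pi=B_\zeta(0)^{-1}\circ\phi(a)\circ B_\zeta(0).
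\]
Set $\Phi=B_\zeta(0)^{-1}$ and $\theta=\Delta_\zeta(0)$. Reducing \eqref{eq:adelic} modulo $T^N$, where $N<p$, gives the congruence for $\Phi$.
\end{proof}

\section{Proof of the Main Estimate}
\label{sec:proof}

We now prove Theorem~\ref{thm:estimate}. In \S\ref{sec:normal} we put the connection into a normal form in characteristic zero. In \S\ref{sec:special} we specialize $q$ to a $p$th root of unity. We compute the valuation of the Frobenius twist of $\nu$ in \S\ref{sec:pcurv}, and compare it with the leading term in \S\ref{sec:leading}.

\subsection{A Normal Form}
\label{sec:normal}

Set $\pi=q-1$. Let $\KK$ be the completion of $k[T^\pm,\pi^\pm]$ for the valuation that is trivial on $k$ and has $\val T=1$, $\val\pi=t$. Since $t$ is irrational, $\KK$ is a field with residue field $k$. We write $\|\cdot\|=e^{-\val}$. The derivation $\partial=T\partial_T$ has norm one.

By \eqref{eq:M} and \eqref{eq:S}, the matrix $A|_{q=1}$ is conjugate under $G|_{z=0}$ to $\exp(-\kappa(w)\star)$. Choose a polynomial $\tilde a\in k[T]$ with $\ord\big(\tilde a-\exp(-\partial\bar u_c)\big)>t$. For some $\delta>0$, every eigenvalue $\lambda$ of $A|_{q=1}$ satisfies
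\begin{equation}
\label{eq:gap}
\ord(\lambda-\tilde a)>t+\delta\ \text{ if $\lambda$ belongs to $c$},\qquad
\ord(\lambda-\tilde a)<t-\delta\ \text{ otherwise}.
\end{equation}
Set $\cA=\tilde a^{-1}A\,\sfs$ and $Y=(\cA-1)/\pi$. These operators act on $H\otimes\KK$. Since $\cA-1$ is topologically nilpotent, $\nabla=\log\cA/\log q$ is defined. It is a connection with respect to $\partial$.

\begin{lemma}
\label{lem:normal}
There is a $\nabla$-invariant decomposition $H\otimes\KK=V_0\oplus V_1$, and a norm with an orthogonal basis adapted to it, such that:
\begin{enumerate}
\item on $V_0$ the basis is orthonormal, and $\nabla=D+B$. Here $D=\partial+S$ with $S$ a diagonal matrix over $k$, and $B$ is a topologically nilpotent matrix of norm at most one which commutes with $D$;
\item on $V_1$ the operator $Y$ is invertible, and $\|Y^{-1}\|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\cite[Theorems 6.5.3 and 6.6.1]{Kedlaya}, the module is a direct sum of cyclic modules of two types. One summand $V_0$ is defined by a monic differential operator with coefficients of norm at most one. Each of the others is defined by an operator whose Newton polygon has a single slope, corresponding to a radius $r>1$. Let $V_1$ be the sum of the latter.

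On a summand of $V_1$ with cyclic vector $v$, give $\nabla^iv$ the norm $r^i$. Then $\|\nabla\|=r$ and $\|\nabla^{-1}\|=r^{-1}$. We have $r\|\pi\|<1$ by topological nilpotence. As $Y=\nabla(1+O(\pi\nabla))$, part (2) follows.

On $V_0$ write $\nabla=\partial+B_0+B_+$, with $B_0$ over $k$ and $\val B_+>0$. We may assume that the semisimple part $S$ of $B_0$ is diagonal. The operator $\partial+\operatorname{ad}S$ is diagonal on matrices with a single monomial entry. On the closed span of its eigenvectors with non-zero eigenvalue, $\partial+\operatorname{ad}B_0$ is an isometric automorphism. So the component of $B_+$ in this span can be removed by successive gauge transformations. Each step raises its valuation by at least the initial value of $\val B_+$, and the process converges. Take $B=B_0-S+B_+$ in the limit.
\end{proof}

The norm in Lemma~\ref{lem:normal} differs from the norm defined by a basis of $H$ by a fixed factor. Below, $O(1)$ denotes a quantity bounded in terms of this factor, $t$ and the exponent $l$. In particular it is independent of $N$ and $p$.

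\subsection{Specialization}
\label{sec:special}

We choose, in this order, a large real number $\Lambda$, a large integer $N$ and a large prime $p$. First we approximate the basis in Lemma~\ref{lem:normal} by Laurent polynomials in $T$ and $\pi$. We do this closely enough that the matrix of $Y$ changes only by terms of valuation at least $\Lambda$. A congruence ``modulo $\Lambda$'' means equality up to such terms.

Each assertion below involves only finitely many elements of $k$. They lie in a finite extension $k_1$ of $E(y)$, where $E\subset\CC$ is a finitely generated field containing $\mathfrak o$. By Cassels' embedding theorem~\cite{Cassels}, for infinitely many $p$ there is an embedding $E\hookrightarrow\QQ_p$ which takes a prescribed finite subset of $E^\times$ to units. Extend the Gauss valuation on $E(y)$ to $k_1$, and let $\cO$ be the completed valuation ring. By enlarging the finite subset we arrange that:
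\begin{itemize}
\item any finitely many non-zero elements of $k_1$, chosen in advance, are units in $\cO$;
\item the extension is unramified, with separable residue field extension.
\end{itemize}
Then $\phi$ extends to $\cO(\!(T)\!)$ as a lift of Frobenius.

Put $q=\zeta$, so that $\pi=\zeta-1$. Let $\KK_p$ be the completion of $\cO[\zeta,p^{-1}][T^\pm]$ for the valuation with $\val T=1$ and $\val\pi=t$. Thus
\[
\val p=(p-1)t .
\]
This field contains $\cO[\zeta](\!(T)\!)$. Specialization preserves the valuation of each of the finitely many Laurent polynomials in $T$ and $\pi$ that we use.

Recall that $a=A_p|_{q=1}$ is congruent to $A|_{q=1}$ modulo $T^N$. The characteristic polynomial of $A|_{q=1}$ is the product of a factor for $c$ and a factor for the other clusters. Their resultant has unit leading coefficient. By Hensel's lemma the factorization lifts to one of the characteristic polynomial of $a$ over $\cO[\![T]\!]$. This gives a projector $e_p\in\cO(\!(T)\!)[a]$.

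Let $\ell$ be a Taylor polynomial of $-\log$ at $1$, of high degree. Let $\nu_p\in\cO(\!(T)\!)[a]$ be the traceless part of $\ell(a)$ on the image of $e_p$, extended by zero. If $N$ and $\deg\ell$ are large, then $\nu_p$ agrees with $G^{-1}(\nu\star)G|_{z=0}$ to any prescribed order in $T$.

For $b\in\cO(\!(T)\!)[a]$ set $\Psi(b)=\Phi\circ\phi(b)\circ\Phi^{-1}$. This is a ring homomorphism. By Proposition~\ref{prop:K},
\begin{equation}
\label{eq:Psi}
\Psi\Big(\sum b_ia^i\Big)=\sum\phi(b_i)\,\Pi^i .
\end{equation}
So $\Psi(b)$ has entries in $\cO[\zeta](\!(T)\!)\subset\KK_p$, although $\Phi$ need not converge in $\KK_p$.

\subsection{The $p$-Curvature on a Cluster}
\label{sec:pcurv}

Let $B^\circ$ be the traceless part of $B$, extended by zero on $V_1$.

\begin{proposition}
\label{prop:pcurv}
We have $p^{-1}\Psi(\nu_p)\equiv zB^\circ$ modulo $\Lambda$, and $\Psi(e_p)$ has norm one. In particular, with respect to a basis of $H$,
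\begin{equation}
\label{eq:upper}
\val\Psi(\nu_p^l)\ge lpt-O(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $Y_p=(\tilde a^{-1}A_p\,\sfs-1)/\pi$, acting on $H\otimes\KK_p$. This is linear over the fixed field of $\sfs$, which has index $p$ in $\KK_p$. In our basis it has blocks $Y_{ij}$, where $\|Y_{00}\|\le1$, the off-diagonal blocks vanish modulo $\Lambda$, and $\|Y_{11}^{-1}\|\le e^{-\delta}$. Here we have decreased $\delta$ if necessary, independently of $p$. The last bound survives specialization because $(\sfs-1)/\pi$ has norm one, so that it is a condition on the matrix $(\tilde a^{-1}A_p-1)/\pi$ alone.

The equations
\[
h=Y_{11}^{-1}(hY_{00}+hY_{01}h-Y_{10}),\qquad
h'=(Y_{00}h'+Y_{01}-h'Y_{10}h')Y_{11}^{-1}
\]
have solutions which vanish modulo $\Lambda$, by the contraction principle. Their graphs give a $Y_p$-invariant decomposition $V_{0,p}\oplus V_{1,p}$.

Set $\mathsf n=\prod_{i=0}^{p-1}\tilde a(\zeta^iT)$. Then $\mathsf n\equiv\phi(\tilde a)$ modulo $p$, and $\mathsf n\equiv1$ modulo $T^p$. We have
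\[
\mathsf n^{-1}\Pi=(1+\pi Y_p)^p .
\]
So the eigenvalues of $\Pi-\mathsf n$ have valuation at least $pt$ on $V_{0,p}$, and at most $p(t-\delta)$ on $V_{1,p}$.

On the other hand, the characteristic polynomial of $\Pi$ is obtained from that of $a$ by applying $\phi$. Consider the Newton polygons of its two factors, centred at $\phi(\tilde a)$. By \eqref{eq:gap}, the eigenvalues of $\Pi-\phi(\tilde a)$ have valuation greater than $p(t+\delta)$ on the image of $\Psi(e_p)$, and less than $p(t-\delta)$ on its kernel. For large $p$ we have $(p-1)t>p(t-\delta)$. Hence the image is $V_{0,p}$ and the kernel is $V_{1,p}$. In particular $\Psi(e_p)$ has norm one.

On $V_{0,p}$ write $\mathsf n^{-1}\Pi=1+pW$, so that
\[
W=\sum_{j=1}^{p-1}\frac1p\binom pj(\pi Y_p)^j+\frac{\pi^p}{p}\,Y_p^p .
\]
We compute modulo $\Lambda$, where $p=0$. Since $\frac1p\binom pj\equiv(-1)^{j-1}/j$, the first sum is $\log(1+\pi Y_p)=(\log q)(D+B)$. The relation $(1+\pi)^p=1$ gives $\pi^p/p\equiv-\log q$ in the same way. Next,
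\[
Y_p\equiv\sum_{j\ge0}\binom{D+B}{j+1}\pi^j .
\]
So $Y_p-D$ commutes with $D$, and is nilpotent of an order that does not depend on $p$. Thus $Y_p^p\equiv D^p\equiv\partial+S^p$. We conclude that
\[
W\equiv-z\,(B+S-S^p).
\]

The eigenvalues of $\Pi$ on $V_{0,p}$ differ by elements of valuation greater than $pt$. So the eigenvalues of $W/z$ all have the same reduction. The reduction of $B$ is nilpotent and commutes with $S$. It follows that the diagonal matrix $S-S^p$ is scalar modulo $p$.

Finally $\Psi(\nu_p)$ is the traceless part of $\ell(\Pi)$ on $V_{0,p}$, and $p^{-1}(\ell(\Pi)-\ell(\mathsf n))\equiv-W$. This proves the congruence. It implies that $\val\Psi(\nu_p)\ge(p-1)t+t$ for the norm of Lemma~\ref{lem:normal}, and \eqref{eq:upper} follows.
\end{proof}

\subsection{The Leading Term}
\label{sec:leading}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Let $b$ be one of the elements $\nu^l$ or $\nu^{n-1}-\gamma\nu^n$, and suppose that it is non-zero. Write $b=T^\mu(\bar b+O(T))$ with $\bar b=\sum\bar b_j\neq0$ and $\bar b_j\in H^{(j)}\otimes k$. Let $b_p$ be the corresponding expression in $e_p$ and $\nu_p$, with $\gamma$ truncated at a high order.

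The leading term of $b_p$ is $T^\mu(\bar b\,\cup)$, because $G$ reduces to a cup product. By Proposition~\ref{prop:K}(2),
\begin{equation}
\label{eq:leading}
T^{-p\mu}\,\Psi(b_p)\equiv\sfS(\zeta)^{-1}\circ\Big(\sum_jp^j\phi(\bar b_j)\,\cup\Big)\circ\sfS(\zeta)\pmod{T^N}.
\end{equation}
Suppose that $\bar b_j\ne0$. The constant term of \eqref{eq:leading} shows that $\val\Psi(b_p)\le p\mu+j(p-1)t$. If also $\val\Psi(b_p)\ge lpt-O(1)$, then letting $p$ grow gives
\begin{equation}
\label{eq:key}
\mu\ge(l-j)\,t .
\end{equation}

Part (1) follows from \eqref{eq:upper} and \eqref{eq:key}, since $j\le n$.

For $b=\nu^n$ we find that $\mu\ge0$, and that $\mu=0$ forces $j=n$. So $\nu^n\equiv f\cdot\pt$ for some $f\in k$. Suppose that $f\neq0$, and consider the coefficient of $T^0$ in $p^{-n}\int_X\Psi(\nu_p^n)1$. By \eqref{eq:leading} it equals $\phi(f)$. By Proposition~\ref{prop:pcurv} it is congruent modulo $\pi$ to the coefficient of $T^0$ in $\int_X(zB^\circ)^n1$. The latter is a Laurent series $\sum f_i\pi^i$ over $k$ which does not depend on $p$. Hence $f_i=0$ for $i<0$, and
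\[
f^p\equiv f_0\pmod p .
\]
The derivatives of $f_0$ with respect to $y$ therefore vanish modulo $p$. Any non-zero derivative could have been chosen in advance to be a unit, so they vanish in $k$. Thus $f_0$ is algebraic over $E$. The reduction of $f$ is then algebraic over $\mathbb F_p$, so the derivatives of $f$ vanish modulo $p$. By the same argument they vanish in $k$. This proves (2).

Now let $b=\nu^{n-1}-\gamma\nu^n$. Part (1) gives $\ord\gamma\ge-t$, and so $\val\Psi(b_p)\ge(n-1)pt-O(1)$. Also $\bar b_n=0$, since $\int_Xb=0$. So \eqref{eq:key}, with $l=n-1$, proves (3).

For (4) we may assume that $C\neq0$. Then $\mu=0$ and $\phi(C)=C$. By \eqref{eq:leading}, the terms of $\sfS(\zeta)^{-1}(C\cup)\sfS(\zeta)$ of order less than $N$ in $T$ have valuation at least $-O(1)$. These terms are specializations of finitely many Laurent polynomials in $\pi$. So the monomials $T^i\pi^j$ with $i<N$ in $\sfS^{-1}(C\cup)\sfS$ satisfy $i+jt\ge-O(1)$. The bound does not depend on $N$, and thus holds for all $i$. Finally \eqref{eq:S} gives
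\[
\sfM^{-1}(C\cup)\sfM=G\,\sfS^{-1}(C\cup)\sfS\,G^{-1},
\]
and $G^{\pm1}$ are power series in $T$ and $z$.
\end{proof}

\section{Wall-Crossing}
\label{sec:walls}

In this section we show that the quantum volume of a family is continuous, and that it does not depend on $\tau$. We call $w\in\sigma^\circ$ \emph{generic} if it is injective on $M$. A generic $w$ defines a valuation $\val_w$ on $\overline{\Frac R}$ with residue field $\CC$. By Corollary~\ref{cor:estimate}(1), $F_c(\xi)$ is the residue class of $\int_X\nu_c(\xi)^n$.

\subsection{Continuity}

\begin{theorem}
\label{thm:continuity}
The quantum volume of a family extends continuously to $\sigma+\RR_{\ge0}\sfk$.
\end{theorem}

\begin{proof}
There are finitely many chambers. So it suffices to show that the polynomials $F^\pm$ of two chambers with a common facet agree on the hyperplane spanned by that facet.

\emph{Crepant walls.} Let $w+t\sfk$ be in the relative interior of the facet, with $w$ rational and $t$ irrational. Since the wall contains $\sfk$, the vector $w$ lies on the wall. Such $w$ are Zariski dense in the wall.

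After scaling $(w,t)$, Theorem~\ref{thm:estimate}(2) shows that $\sum_c\int_X\nu_c(w)^n$ is congruent modulo $T$ to a complex number. This number depends only on $(w,t)$, because the sum is symmetric in the eigenvalues. On the other hand, $w$ lies in the closed cone $\sigma_v$ of either chamber, and the clusters at $(w,t)$ are those of that chamber. So the reduction modulo $T$ can be computed from the Laurent expansion of either chamber, as the sum of the terms $x^m$ with $w(m)=0$. Being constant, it equals the coefficient of $x^0$. Thus $F^+(w)=F^-(w)$.

\emph{Discrepant walls.} Let the wall be $m^\perp$, with $\sfk(m)=-1$. Choose a generic $w$ such that $w+t_0\sfk$ is in the relative interior of the facet, where $t_0=w(m)$. A cluster $c$ for $t$ slightly less than $t_0$ is a union of clusters $c_i$ for $t$ slightly greater than $t_0$.

Each difference $\bar u_{c_i}-\bar u_c$ is a multiple of $x^m$ plus terms of higher valuation. Let $\xi\in m^\perp$. Then $\delta_i=\partial_\xi(\bar u_{c_i}-\bar u_c)$ has valuation greater than $t_0$. We have
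\[
\int_X\nu_c(\xi)^n=\sum_i\sum_{l=0}^n\binom nl\,\delta_i^{\,n-l}\int_X\nu_{c_i}(\xi)^l .
\]
By Corollary~\ref{cor:estimate}(1), in the limit $t\to t_0$, the last integral has valuation at least $(l-n)t_0$. So all terms with $l<n$ have positive valuation, and $F_c(\xi)=\sum_iF_{c_i}(\xi)$.
\end{proof}

\subsection{Independence of the Parameter}

\begin{theorem}
\label{thm:bulk}
The quantum volume of a family does not depend on $\tau$.
\end{theorem}

\begin{proof}
Let $\{b_i\}$ be a homogeneous basis of $H$. Adjoin variables $s_i$ of degree $1-\deg b_i$, replace $\sigma$ by its product with an orthant, and replace $\tau=\sum\tau_ib_i$ by $\sum(\tau_i+s_i)b_i$. Let $V_\tau(w,w',t)$ be the quantum volume of this enlarged family, where $w'$ records the valuations of the $s_i$. By Corollary~\ref{cor:estimate}(3) and Theorem~\ref{thm:continuity}, it does not depend on $w'$. By continuity we may take $(w,w',t)$ to be generic in what follows.

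Suppose that $w'$ is large. Then the operators $\kappa(\xi)\star$, and hence the idempotents of the clusters, are arbitrarily close to those of the original family. So $V_\tau$ is the quantum volume of the original family.

Suppose that $w'$ is small. Then each $\tau_i/s_i$ has positive valuation and degree zero. The substitution $s_i\mapsto s_i(1+\tau_i/s_i)$ extends to an automorphism $\Theta$ of the algebraic closure of the completed ground field. It preserves valuations, residue classes and degrees. It takes the quantum product and Euler element for $0$ to those for $\tau$. Moreover, with superscripts denoting the parameter,
\[
\kappa^\tau(\xi)=\Theta\kappa^0(\xi)+\sum_i\epsilon_i\,\Theta\kappa^0(s_i\partial_{s_i}),
\qquad \epsilon_i=\partial_\xi\log(1+\tau_i/s_i).
\]
The same relation holds for the $\nu_c$. The $\epsilon_i$ have positive valuation. By Corollary~\ref{cor:estimate}(1) they do not affect the residue class of $\int_X\nu_c(\xi)^n$. Thus $V_\tau=V_0$.
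\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1) and (2)]
Apply Theorem~\ref{thm:continuity} to the standard families, whose cones exhaust $\cK_X$. The resulting functions agree on overlaps, since at generic points they are all given by \eqref{eq:qvol}. The polynomial $F$ is invariant under all automorphisms of $\CC$, so its coefficients are rational.

If $\alpha\in\cK_X$ then we may take $t$ arbitrarily small. There is then a single cluster, its idempotent is $1$, and $F(\alpha)=\alpha^n$.

Finally, as $t$ increases with $\omega$ fixed off the crepant walls, the partition into clusters can only become finer. So it changes at most $\dim H-1$ times. For general $\omega$, approach $\omega$ from the interior of one cone $\sigma_v$ and use continuity.
\end{proof}

\section{Blow-Ups}
\label{sec:blowup}

We now prove Theorem~\ref{thm:main}(3) and Corollary~\ref{cor:main}. Let $i\colon Z\hookrightarrow X$ be the centre of the blow-up, and let $\rho_Z$ be the first Chern class of its normal bundle.

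\subsection{Iritani's Decomposition}

Let $\mathfrak q$ be the Novikov variable of a line in a fibre of $E\to Z$. It has degree $r-1$. Map the Novikov rings of $\tX$, $X$ and $Z$ to the graded completion $\CC[\mathfrak q^{\pm1/(2r-2)}][\![Q]\!]$. A class $\tilde d$ on $\tX$ goes to $Q^{\varphi_*\tilde d}\mathfrak q^{-E\cdot\tilde d}$, and a class $d$ on $Z$ goes to $Q^{i_*d}\mathfrak q^{-\rho_Z\cdot d/(r-1)}$.

We use the following consequence of~\cite[Theorem 5.18]{Iritani}, obtained by setting $z=0$ and taking the parameter on $\tX$ to be zero. There are parameters $\tau$ on $X$ and $\varsigma_0,\dots,\varsigma_{r-2}$ on $Z$, homogeneous of degree one, and an isometry
\[
H^{\rm even}(\tX)\longrightarrow H^{\rm even}(X)\oplus H^{\rm even}(Z)^{\oplus(r-1)}
\]
over this ring, with the following properties.
\begin{itemize}
\item It intertwines $\kappa(\xi)\star$ on $\tX$ with the direct sum of the operators $\kappa(\xi)\star$ at the parameters $\tau$ and $\varsigma_j$.
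\item The components $f_X,f_0,\dots,f_{r-2}$ of the image of $1$ are homogeneous, and $f_X$ has degree zero.
\item At $Q=0$ we have $f_X=1+O(\mathfrak q^{-1})$, $\tau=O(\mathfrak q^{-1})$ and $\varsigma_j=\lambda_j+h_j+O(\mathfrak q^{-1/(r-1)})$. Here the $\lambda_j$ are distinct non-zero scalar multiples of $\mathfrak q^{1/(r-1)}$, and $h_j$ is a constant multiple of $\rho_Z$.
\end{itemize}

\subsection{Invariance of the Quantum Volume}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By continuity we may take $\tilde\omega$ and $t>t_0$ to be generic. For small generic $\delta>0$ set
\[
w=\tilde\omega+(t_0+\delta)K_{\tX},\qquad t'=t-t_0-\delta .
\]
On homogeneous elements, the valuations $\val_w$ and $\val_{\tilde\omega}$ differ by a fixed multiple of the degree. So we can compute the clusters and the quantum volume of $\tX$ using $(w,t')$ in place of $(\tilde\omega,t)$.

A monomial $Q^d\mathfrak q^j$ of degree $e$ has
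\begin{equation}
\label{eq:valw}
\val_w(Q^d\mathfrak q^j)=(\omega+t_0K_X)\cdot d-\delta e .
\end{equation}
For $d\ne0$ the first term is bounded below by a positive multiple of the length of $d$. Only finitely many degrees $e$ occur. So for small $\delta$, all monomials of $\tau$, of $f_X-1$ and of $\varsigma_j-\lambda_j-h_j$ are positive on a neighbourhood of $w$.

Thus $\tau$ defines a family for $X$, and $\varsigma_j-\lambda_j-h_j$ defines a family for $Z$. In both, $\sigma$ is a small cone around $w$ and $\sfk=K_{\tX}$. The term $\lambda_j$ only shifts the eigenvalues, and $h_j$ can be absorbed by rescaling $\mathfrak q^{1/(2r-2)}$.

Eigenvalues of the Euler element from different summands differ by elements of valuation $-\delta$. So each cluster of $\tX$ is a cluster of a single summand. Since the decomposition is an isometry, such a cluster contributes the residue class of
\[
\big(\nu_c(\xi)^n\star f,\ f\big),
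\]
computed in that summand, where $f$ is the corresponding component of the image of $1$.

For the summand $X$ we have $\val_w\nu_c(\xi)^n\ge0$ and $\val_w(f_X-1)>0$. So these clusters contribute the quantum volume of the family defined by $\tau$. By Theorem~\ref{thm:bulk} this is $\qvol_X(\omega+tK_X)$.

For a summand $Z$, Corollary~\ref{cor:estimate}(1) gives $\val_w\nu_c(\xi)^n\ge(n-\dim Z)t'=rt'$. By \eqref{eq:valw}, $\val_wf_j\ge-O(\delta)$. So for small $\delta$ these clusters contribute nothing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Any two elements of $\cK_X$ lie in the cone $\sigma$ of some standard family. By homogeneity and Theorem~\ref{thm:continuity}, the limit for either of them is the value at $K_X$ of the continuous extension of $\qvol_X$ to $\sigma+\RR_{\ge0}K_X$. This value is rational.

Theorem~\ref{thm:main}(3), with $\omega$ ample and $t_0$ small, shows that $\qvol(X)$ is invariant under blow-ups. By the Weak Factorization Theorem~\cite{AKMW} it is a birational invariant.

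Formula \eqref{eq:qvol} involves only genus-zero Gromov--Witten invariants, $c_1(X)$, and classes near $\omega$. Taking $\omega$ to be the class of the K\"ahler form, we obtain symplectic invariance from~\cite{Siebert}.

Finally, if $K_X$ is nef then $\omega+tK_X\in\cK_X$ for all $t\geq0$. So $\qvol(X)=K_X^n=\vol(K_X)$.
\end{proof}

\section{The Classical Volume}
\label{sec:classical}

In this section we prove Theorems~\ref{thm:gradient} and~\ref{thm:comparison}. Throughout, $X$ is not uniruled.

\subsection{Directions in which the Quantum Volume is Constant}

\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
Work in a standard family. By continuity it suffices to show that, on each chamber that meets $U$, each $F_c$ is invariant under translation by $D$. We may assume that $F_c\ne0$.

Take $(w,t)$ in the chamber, with $\alpha=w+tK_X\in U$, $w$ rational, $t$ irrational and $F_c(w)\ne0$. Such $w$ are Zariski dense. Scale $(w,t)$ so that Theorem~\ref{thm:estimate} applies; this does not change $\cE_X(\alpha)$. By Corollary~\ref{cor:estimate}(2), the class $nC$ is the gradient of $F_c$ at $w$. In particular $C$ has complex coefficients, and we must show that $(C,D)=0$.

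No rational curve passes through a very general point of $X$. So the $J$-function has the form
\[
\sfM1=1+\sum_\beta Q^\beta z^{K_X\cdot\beta-1}j_\beta+(\text{classes of degree at least two}).
\]
By \eqref{eq:M} we have $\sfM w=(z\partial_w+w)\sfM1$, where we regard $w$ as an element of $H^{(1)}$. Also $\int_X\sfM^{-1}\pt=(\pt,\sfM(-z)1)=1$. Therefore
\[
\int_X\sfM^{-1}(C\cup\sfM w)=(C,w)+\sum_\beta(w\cdot\beta)\,(C,j_\beta)\,Q^\beta z^{K_X\cdot\beta}.
\]
Theorem~\ref{thm:estimate}(4) now shows that $\alpha\cdot\beta$ is bounded below on the set of $\beta$ with $(C,j_\beta)\ne0$. So $C$ annihilates $\cE_X(\alpha)$, which contains $D$.
\end{proof}

\begin{example}
Suppose that $X$ contains a divisor $E\cong\PP^{n-1}$ with normal bundle $\cO(-d)$, where $0<d<n$. Let $X\to X'$ be its contraction, which is singular if $d>1$. If $\ell$ is the class of a line in $E$, the mirror theorem for concave bundles gives
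\[
j_{k\ell}=(-1)^{dk-1}\frac{(dk-1)!}{(k!)^n}\,E .
\]
So $E\in\cE_X(\alpha)$ whenever $\alpha\cdot\ell<0$. Let $P$ be the pull-back of an ample class on $X'$. For small $s>0$ the class $P+sE$ lies in $\Adj_X$, and Theorems~\ref{thm:main} and~\ref{thm:gradient} give $\qvol_X(P+sE)=P^n$. Thus the quantum volume computes intersection numbers on $X'$.
\end{example}

\subsection{The Comparison}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Both sides are continuous, so we may take $\omega$ and $t>0$ to be rational. The class $K_X$ is pseudo-effective~\cite{BDPP}, so $\alpha=\omega+tK_X$ is big. Its section ring is finitely generated~\cite{BCHM}. Hence there is a composition $h\colon Y\to X$ of blow-ups along smooth centres such that
\[
h^*\alpha=P+N_\sigma(h^*\alpha),
\]
with $P$ rational and nef, and $P^n=\vol(\alpha)$.

Apply Theorem~\ref{thm:main}(3) to each blow-up in turn, with $t_0$ small and rational. We obtain an ample class $\omega_Y$ such that $\alpha_Y=\omega_Y+tK_Y$ satisfies $\qvol_Y(\alpha_Y)=\qvol_X(\alpha)$, and such that $\alpha_Y-h^*\alpha$ is effective and exceptional. So $\alpha_Y=P+N$, where $N=N_\sigma(\alpha_Y)$.

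For $0<s\le1$ consider
\[
P+sN=\big(s\omega_Y+(1-s)P\big)+st\,K_Y\ \in\ \Adj_Y .
\]
Its negative part is $sN$, and the coefficients of $N_\sigma$ are continuous on the big cone~\cite[Chapter III]{Nakayama}. So each component of $N$ is a component of the negative part of every nearby class. Conjecture~\ref{conj} for $Y$ and Theorem~\ref{thm:gradient} imply that $\qvol_Y(P+sN)$ does not depend on $s$.

Now choose a standard family for $Y$ whose cone $\sigma$ contains $P$, and contains $\omega_Y$ in its interior. By Theorem~\ref{thm:continuity}, $\qvol_Y$ extends continuously to $\sigma+\RR_{\ge0}K_Y$. Approaching $P$ from $\sigma^\circ$ shows that its value at $P$ is $P^n$. Letting $s\to0$, we conclude that $\qvol_X(\alpha)=P^n=\vol(\alpha)$.
\end{proof}

\end{document}
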